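# Elliptic Fock spaces and the XYZ spin chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kashiwara, Miwa, Petersen and Yung constructed highest weight modules from wedge products defined by an R-matrix. We give a Hilbert space version of their construction for Baxter's elliptic R-matrix, and use it to diagonalize the infinite antiferromagnetic XYZ chain.

The wedge space is shown to decompose into tensor products of a highest weight module with its dual. Normally ordered monomials form a base of this module, and a unitary vertex operator realizes it as a semi-infinite tensor product of copies of $\mathbb C^2$.

As a consequence we determine all periodic ground states of the chain. We prove the completeness of the multi-kink states, the corner transfer matrix formula for the half chain, and the Baxter–Kelland formula for the order parameter.

**Contents.** 1. Introduction. 2. Preliminary. 3. Wedge products. 4. Highest weight modules. 5. Vertex operator. 6. Two point functions. 7. The XYZ chain. Appendix A. Solutions of the Yang–Baxter equation. Appendix B. Periodic ground states.

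## 1. Introduction

The application of representation theory to solvable lattice models rests on three postulates.

(a) The half-infinite chain is a highest weight module, graded by the corner transfer matrix.

(b) The infinite chain is the tensor product of this module with its dual.

(c) This tensor product is a Fock space of particles, on which the Hamiltonian is diagonal.

They were formulated for the XXZ chain in [DFJMN]. Postulate (a) is the motivation of [KMPY], where highest weight modules of quantum affine algebras are built from semi-infinite wedges by means of perfect crystals.

For the eight-vertex model and its Hamiltonian, the XYZ chain, the same picture was conjectured in [JMN, F1, F2]. In this case the R-matrix is elliptic, and the Hopf algebra symmetry is lost. We prove (a), (b) and (c) for the antiferromagnetic XYZ chain.

### 1.1. The XYZ chain

Let $X,Y,Z$ be the Pauli matrices, and consider
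$$H_{XYZ}=\tfrac12\sum_{j\in\mathbb Z}\bigl(J_1X_jX_{j+1}+J_2Y_jY_{j+1}+J_3Z_jZ_{j+1}\bigr).$$
For $0<x<1$ and $|y|<x$ we take
$$J_1=2\sum_{n\ \rm odd}\frac{x^n-y^n}{1-x^ny^n},\qquad J_2=2\sum_{n\ \rm odd}\frac{x^n+y^n}{1+x^ny^n},\qquad J_3=1+2\sum_{n\ \rm even}\frac{x^n+y^n}{1+x^ny^n},\tag{1.1}$$
where $n>0$. For $y\ge0$, write $xy=e^{-\pi K'/K}$ and $x=e^{-\pi\lambda/2K}$. The Fourier series of the Jacobi functions give
$$J_1:J_2:J_3=\operatorname{cn}(\lambda,k'):\operatorname{dn}(\lambda,k'):1,\qquad 0<\lambda<K'.$$
Hence, up to scale and a permutation of the axes, (1.1) covers every triple of positive couplings with a unique largest member.

Let $\mathbb T$ be the unit circle. Put $p=x^2y^2$ and
$$\varepsilon(\xi)=1+2\sum_{n\ge1}\frac{(-x)^n}{1+x^{2n}}(\xi^{2n}+\xi^{-2n})\qquad(\xi\in\mathbb T).$$
This is a positive multiple of a dn function of nome $x$. Its minimum is $\varepsilon(1)=\prod_{n\ge1}\bigl(\frac{1-x^n}{1+x^n}\bigr)^2$. The wedge spaces $\mathcal F_n\subset L^2(\mathbb T^n)$ are defined in §3.1.

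**Theorem 1.1.1.** *Let the couplings be given by (1.1).*

(i) *The chain has two pure ground states $\omega_\pm$ which are exchanged by the unit translation. Every periodic ground state is a convex combination of them.*

(ii) *The GNS space of $\omega_\pm$ is $\bigoplus_{n\ \rm even}\mathcal F_n$, and the Hamiltonian acts on $\mathcal F_n$ as multiplication by $\varepsilon(\xi_1)+\dots+\varepsilon(\xi_n)$. In particular, the gap is $2\varepsilon(1)$ and the rest of the spectrum is absolutely continuous. The same formula on $\bigoplus_{n\ \rm odd}\mathcal F_n$ gives the Hamiltonian of the kink sector.*

(iii) *The observables at the sites $j\ge1$ generate a type I factor $B(\mathcal K)$. On it the state has the density matrix $x^{2L}/\operatorname{tr}x^{2L}$, where $L$ is self-adjoint and $\operatorname{tr}t^L=\prod_{n\ge1}(1+t^n)$.*

(iv) *We have $\omega_\pm(Z_j)=\pm(-1)^jP$, where*
$$P=\prod_{n\ge1}\left(\frac{1-x^{2n}}{1+x^{2n}}\cdot\frac{1+p^n}{1-p^n}\right)^2 .$$

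The kink sector is the representation obtained by reversing all spins at the sites $j\le0$.

The formulas in the theorem have long been expected. The energy $\varepsilon$ was found by the Bethe Ansatz in [JKM]. The spectrum in (iii) is that of Baxter's corner transfer matrix [B], interpreted as an entanglement spectrum in [PKL, EER]. The formula for $P$ was conjectured by Baxter and Kelland [BK], and derived in [JMN] from assumptions on vertex operators.

Vertex operators for this model were constructed algebraically by a quasi-Hopf twist in [JKOS], and their traces were computed by free fields in [LP]. These works take the identification with the lattice model as a postulate. Recent related work treats the finite chain [Q] and Baxter's polarization formula for the isotropic six-vertex model [V]. To our knowledge, Theorem 1.1.1 has not been proved before for $J_1\ne J_2$.

We do not treat the couplings with $J_1J_2J_3<0$, where bound states are expected, nor the Gibbs measures of the eight-vertex model.

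### 1.2. Wedge products and normal ordering

Our method is to start from the particles and to reconstruct the chain. As in [KMPY], we divide a tensor power by the kernel of $R-1$. Here $R$ is Baxter's matrix with parameters $(x,-y/x)$, normalized by crossing symmetry.

On the wedge space act two commuting families of fields $\psi_k$, $\psi'_k$. This is the construction of wedge-local fields of [Le, LS, CL], transferred from the line to the circle. On the circle the modular operator is $x^{2D}$, where $D$ has integral spectrum. We show that this forces the existence of highest weight vectors. The normal ordering rule for the $\psi_k$ has the same shape as the rules in [KMPY, F2].

### 1.3. The semi-infinite tensor product

Multiplication by an inner function gives an endomorphism of the field algebra, as in [LW]. An endomorphism of $B(\mathcal K)$ is implemented by a family of isometries [La]. We prove that here there are exactly two, so that $\mathcal K\simeq\mathbb C^2\otimes\mathcal K$. They are the components of the vertex operator. Their commutation relation turns out to be given by Baxter's matrix with parameters $(x,y)$, and this identifies the Hamiltonian.

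The paper is arranged as follows. Section 2 recalls the R-matrix. The wedge space is defined in section 3 and decomposed in section 4. In section 5 we construct the vertex operator, and in section 6 we compute its two point functions. Section 7 completes the proof of Theorem 1.1.1, except for the classification of periodic ground states, which is in Appendix B. Appendix A contains a uniqueness lemma used in section 6.

## 2. Preliminary

### 2.1. Notations

Inner products are antilinear in the first argument. The circle carries its Haar probability measure. We set $(z;p)_\infty=\prod_{n\ge0}(1-zp^n)$.

The letters $s,s_1,s_2,\dots$ denote signs. The space $\mathbb C^2$ has the base $|s\rangle$, with $X|s\rangle=s|s\rangle$, $Z|s\rangle=|{-s}\rangle$ and $Y=iXZ$.

### 2.2. R-matrix

In this subsection $0<x<1$ and $|y|<1$. Define
$$\chi(\zeta)=\exp\Bigl(-\sum_{n\ge1}\frac{\zeta^{2n}}n\frac{x^{2n}-p^n}{(1-p^n)(1+x^{2n})}\Bigr),$$
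$$G_0(\zeta)=\chi(\zeta)\frac{(xy^2\zeta;p)_\infty}{(x\zeta;p)_\infty},\qquad G_1(\zeta)=\chi(\zeta)\frac{(y\zeta;p)_\infty}{(x^2y\zeta;p)_\infty}.$$
Writing $\chi$ as an infinite product, we see that $G_0$ and $G_1$ are holomorphic near $|\zeta|\le x^{-1}$. Moreover $G_0\neq0$ for $|\zeta|<x^{-1}$, and $G_1\ne0$ for $|\zeta|\le1$. We have
$$G_0=1+\frac{x(1-y^2)}{1-p}\zeta+\cdots,\qquad G_1=1-\frac{y(1-x^2)}{1-p}\zeta+\cdots.\tag{2.1}$$
Set
$$R_0(\zeta)=\frac{G_0(\zeta)}{G_0(\zeta^{-1})},\qquad R_1(\zeta)=\zeta^{-1}\frac{G_1(\zeta)}{G_1(\zeta^{-1})},\qquad C_s=\tfrac12(R_0+sR_1),$$
and
$$R(\zeta)|s_1,s_2\rangle=\sum_sC_s(s_1s_2\zeta)\,|ss_2,ss_1\rangle .\tag{2.2}$$
Write $R_0=c+b$ and $R_1=a+d$, where $a,b$ are odd in $\zeta$ and $c,d$ are even. Then
$$2R=(c+a)+(b+d)X\otimes X-(b-d)Y\otimes Y+(c-a)Z\otimes Z .$$
Up to conjugation by $1\otimes X$, this is the braid form of Baxter's matrix in the normalization of [JMN, F1]. We use the following known properties ([B, Ch. 10], [F1]).

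**(U)** $R(\zeta)$ is unitary on $\mathbb T$, $R(\zeta)R(\zeta^{-1})=1$ and $R(1)=1$.

**(Y)** $R_{12}(\zeta)R_{23}(\zeta\zeta')R_{12}(\zeta')=R_{23}(\zeta')R_{12}(\zeta\zeta')R_{23}(\zeta)$.

**(C)** $C_s$ is holomorphic near $1\le|\zeta|\le x^{-1}$, and $C_s(1/x\zeta)=C_s(s\zeta)$.

Differentiating $\log R_0$ and $\log R_1$ at $\zeta=\pm1$, we find
$$R'(1)=\mathrm{const}-h,\qquad h=-\tfrac12(J_1X\otimes X-J_2Y\otimes Y+J_3Z\otimes Z).\tag{2.3}$$

From now on $|y|<x$. The superscript $\vee$ means that $y$ is replaced by $-y/x$.

### 2.3. Spin chains

Conjugation by $Y$ at the odd sites turns $H_{XYZ}$ into $\sum_jh_j$, where $h_j$ is $h$ acting at the sites $j,j+1$. We work with this form of the chain.

Let $\mathfrak A$ be the $C^*$-algebra generated by the local observables. We use three standard facts [BR, 6.2.4, 5.3.19, 6.2.58].

1. The generator of the dynamics is the closure of the derivation $A\mapsto i\sum_j[h_j,A]$ on local observables.
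2. In the GNS representation $\pi$ of a ground state, the time evolution belongs to $\pi(\mathfrak A)''$.
3. A translation invariant ground state minimizes the expectation of $h_j$ among translation invariant states.

## 3. Wedge products

### 3.1. Definition of the wedge space

Let $\mathcal H=L^2(\mathbb T)$ and $\epsilon_k(\xi)=\xi^k$. Define an operator on $\mathcal H^{\otimes2}$ by
$$(\sigma F)(\xi_1,\xi_2)=-\sum_sC_s^\vee(\xi_1/\xi_2)F(s\xi_2,s\xi_1).$$
Associate to $F$ the vector valued function $\hat F(\xi_1,\xi_2)=\sum F(s_1\xi_1,s_2\xi_2)|s_1,s_2\rangle$. Then $\sigma$ becomes $\hat F\mapsto-R^\vee(\xi_1/\xi_2)\hat F(\xi_2,\xi_1)$.

By (U) and (Y), the operators $\sigma_1,\dots,\sigma_{n-1}$ acting on neighbouring variables generate a unitary action of the symmetric group on $\mathcal H^{\otimes n}$. Let $\mathcal F_n$ be the space of invariants and $\Pi_n$ the projection onto it. Thus $\mathcal F_n$ is the Hilbert space quotient of $\mathcal H^{\otimes n}$ by the kernels of the $\sigma_a+1$.

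Put $\mathcal F=\bigoplus_n\mathcal F_n$, with the vacuum $\Omega=1\in\mathcal F_0$. Let $\mathcal F^{\rm fin}$ be the algebraic direct sum, and $\mathcal F^{\rm ev}$, $\mathcal F^{\rm odd}$ the parts with $n$ even and odd. Let $D$ be the total degree in $\xi_1,\dots,\xi_n$.

### 3.2. Fields

For $F\in\mathcal F_n$ and $\epsilon\in\mathcal H$ set
$$z^*(\epsilon)F=\sqrt{n+1}\,\Pi_{n+1}(\epsilon\otimes F),\qquad\tilde z^*(\epsilon)F=\sqrt{n+1}\,\Pi_{n+1}(F\otimes\epsilon).$$
Let $z(\epsilon)$ and $\tilde z(\epsilon)$ be the adjoints. For $k\in\mathbb Z$ define
$$\psi_k=x^{k/2}z^*(\epsilon_{-k})+x^{-k/2}z(\epsilon_k),\qquad\psi'_k=x^{-k/2}\tilde z^*(\epsilon_{-k})+x^{k/2}\tilde z(\epsilon_k).\tag{3.1}$$
Both operators lower $D$ by $k$. On $\mathcal F^{\rm fin}$ their adjoints are $\psi_{-k}$ and $\psi'_{-k}$.

**Proposition 3.2.1.** *We have $[\psi_k,\psi'_l]=0$ on $\mathcal F^{\rm fin}$.*

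*Proof.* Left and right creation operators commute, and so do their adjoints. Write $\Pi_{n+1}$ as a sum over cosets. For $F\in\mathcal F_n$ we obtain
$$I=[z(\epsilon_k),\tilde z^*(\epsilon_{-l})]F=(\epsilon_k^*\otimes1)\,\sigma_1\cdots\sigma_n(F\otimes\epsilon_{-l}),$$
$$I'=[\tilde z(\epsilon_l),z^*(\epsilon_{-k})]F=(1\otimes\epsilon_l^*)\,\sigma_n\cdots\sigma_1(\epsilon_{-k}\otimes F).$$
Both have the form
$$(-1)^n\sum_{s_1,\dots,s_n}F(s_1\xi_1,\dots,s_n\xi_n)\int_{\mathbb T}\eta_0^{-k}\eta_n^{-l}\prod_{a=1}^nc_a\;d\eta_0,\qquad\eta_a=s_a\eta_{a-1}.$$
For $I$ we have $c_a=C^\vee_{s_a}(\eta_{a-1}/\xi_a)$. For $I'$ we have $c_a=C^\vee_{s_a}(\xi_a/\eta_a)$, which equals $C^\vee_{s_a}(\eta_{a-1}/x\xi_a)$ by (C).

Moving the contour in $I$ to $|\eta_0|=x^{-1}$ gives $I=x^{k+l}I'$. Hence $[\psi_k,\psi'_l]F=x^{-(k+l)/2}I-x^{(k+l)/2}I'=0$. ∎

Let $\mathcal O$ be the algebra of functions $f(w)=\sum f_kw^k$ holomorphic near $x^{1/2}\le|w|\le x^{-1/2}$. Call $f$ *real* if it is real on $\mathbb T$. Put $\psi(f)=\sum f_k\psi_k$, and similarly $\psi'(f)$.

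On $\mathcal F_n$ these operators have norm $O(\sqrt{n+1})$. Hence the vectors of $\mathcal F^{\rm fin}$ are entire analytic for them. For real $f$ they are essentially self-adjoint, and the groups generated by $\psi(f)$ and $\psi'(f')$ commute. Let $\mathcal M$ be the von Neumann algebra generated by the $e^{i\psi(f)}$ with $f$ real.

### 3.3. The modular operator

**Proposition 3.3.1.** *The vector $\Omega$ is cyclic and separating for $\mathcal M$, and its modular operator is $x^{2D}$. In particular,*
$$\|M^*\Omega\|=\|x^DM\Omega\|\quad(M\in\mathcal M),\qquad\|M^*\Omega\|=\|x^{-D}M\Omega\|\quad(M\in\mathcal M').\tag{3.2}$$

*Proof.* By induction on $n$, the vectors obtained from $\Omega$ by words in the $\psi_k$ span a dense subspace. The same holds for the $\psi'_k$. This proves the first assertion.

Let $Q$ be a word in the $\psi_k$ which raises $D$ by $d$, and $Q'$ the reversed word in the $\psi'_k$. Since $\psi_k\Omega=x^k\psi'_k\Omega$, we have $Q\Omega=x^{-d}Q'\Omega$. If $M$ is a word in the $\psi_k$ or an element of $\mathcal M$, moving $Q'$ across $M$ gives
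$$\langle M^*\Omega,Q\Omega\rangle=x^{-2d}\langle Q^*\Omega,M\Omega\rangle .$$
The case of words shows that $Q\Omega\mapsto x^{-d}Q^*\Omega$ defines an antiunitary involution $J$. The other case shows that $M^*\Omega=Jx^DM\Omega$ for homogeneous $M\in\mathcal M$.

The group $u^D$ ($u\in\mathbb T$) normalizes $\mathcal M$. By Fejér summation, the vectors $M\Omega$ with $M$ homogeneous span a core for the Tomita operator. They also span a core for $x^D$. ∎

## 4. Highest weight modules

### 4.1. The normal ordering rule

Let $\mathcal D$ be the linear span of $\mathcal M'\mathcal F^{\rm fin}$. The $\psi(f)$ act on $\mathcal D$ and commute there with $\mathcal M'$. The vectors of $\mathcal D$ are again entire analytic.

Write $G_e^\vee(\zeta)=\sum_j\beta_{e,j}\zeta^j$ and $\kappa=G_0^\vee(x)^{1/2}>0$.

**Lemma 4.1.1.** *Suppose that $v\in\mathcal D$ is killed by $\psi_k$ for all large $k$. Then the following relations hold on $v$:*
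$$\sum_{j\ge0}\beta_{0,j}(\psi_{m-j}\psi_{n+j}+\psi_{n-j}\psi_{m+j})=\kappa^2(x^m+x^{-m})\delta_{m+n,0}\qquad(m+n\text{ even}),\tag{4.1}$$
$$\sum_{j\ge0}\beta_{1,j}(\psi_{m-j}\psi_{n+j}+\psi_{n+1-j}\psi_{m-1+j})=0\qquad(m+n\text{ odd}).\tag{4.2}$$

*Proof.* We have
$$\psi_m\psi_n\Omega=\sqrt2\,x^{(m+n)/2}\,\Pi_2(\xi_1^{-m}\xi_2^{-n})+\delta_{m+n,0}\,x^{-m}\Omega .$$
Let $F$ be a symmetric Laurent polynomial of even degree. Then $\sigma=-1$ on $G_0^\vee(\xi_1/\xi_2)F$ and on $\xi_1^{-1}G_1^\vee(\xi_1/\xi_2)F$. Hence both relations hold on $\Omega$, as norm convergent series.

Let $\Sigma_r$ be the difference of the two sides, with the sum truncated at $j=r$. Its adjoint is the same expression for $(-n,-m)$. Therefore $\Sigma_r^*\Omega\to0$. For $M\in\mathcal M'$ we get
$$\langle M\Omega,\Sigma_rv\rangle=\langle M\Sigma_r^*\Omega,v\rangle\to0 .$$
But $\Sigma_rv$ is independent of $r$ for large $r$, and $\mathcal M'\Omega$ is dense. ∎

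**Lemma 4.1.2.** *Let $N\ge0$, and let $v\in\mathcal D$ be killed by $\psi_k$ for $k>N$. Then $\psi_{k_1}\cdots\psi_{k_r}v$ is a linear combination of the vectors*
$$\psi_{n_1}\cdots\psi_{n_{r'}}v,\qquad n_1<\dots<n_{r'}\le N,\quad r'\le r,\quad\textstyle\sum n_a=\sum k_a .$$
*The coefficients do not depend on $v$, and are real analytic in $(x,y)$.*

*Proof.* We use induction on $r$, the cases $r\le1$ being clear. By the induction hypothesis, a word of length less than $r$ kills $v$ if the sum of its indices exceeds $(r-1)N$. Hence Lemma 4.1.1 applies to $\psi_{k_3}\cdots\psi_{k_r}v$, and we can use descending induction on $k_2+\dots+k_r$.

We may assume that $k_2<\dots<k_r\le N$. If $k_1\ge k_2$, take the relation with $(m,n)=(k_1,k_2)$. The coefficient of $\psi_m\psi_n$ in it is $1$ or $2$. Every other term is a constant or has a larger second index. ∎

### 4.2. Decomposition of the wedge space

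Call $v\in\mathcal D$ a *highest weight vector of sign $\pm$* if $\psi_kv=0$ for $k>0$ and $\psi_0v=\pm\kappa v$.

Suppose only that $v$ is killed by the positive modes. Then so is $\psi_0v$, by Lemma 4.1.2, and $\psi_0^2v=\kappa^2v$ by (4.1). Thus $v$ is a sum of highest weight vectors.

Let $v$ be a highest weight vector of norm one. By Lemma 4.1.2, the module it generates under the $\psi_k$ is spanned by the *normally ordered vectors*
$$\psi_{-n_1}\cdots\psi_{-n_r}v,\qquad n_1>\dots>n_r>0 .\tag{4.3}$$
The same lemma computes their inner products. These depend only on the sign, and vanish unless the degrees $\sum n_a$ agree. Since the vectors are analytic, their closed span is $\overline{\mathcal Mv}$. So we get a representation $\mathcal K_\pm$ of $\mathcal M$ which depends only on the sign.

An intertwiner between two such representations sends $v$ to a vector orthogonal to the images of all negative modes, that is, to a multiple of the highest weight vector. Hence $\mathcal K_+$ and $\mathcal K_-$ are irreducible and inequivalent.

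**Theorem 4.2.1.** *We have $\mathcal M\simeq B(\mathcal K_+)\oplus B(\mathcal K_-)$.*

*Proof.* The closed span of the $\mathcal Mv$, over all highest weight vectors $v$, is stable under $\mathcal M$, $\mathcal M'$ and $u^D$. Let $E_0$ be the projection onto its orthogonal complement. It is central and commutes with $D$. Suppose that $E_0\ne0$.

For $k>0$, let $E_k\in\mathcal M'$ be the projection onto $\overline{\mathcal M\psi_k\Omega}$. The operator $M\Omega\mapsto M\psi_k\Omega$ is a restriction of $x^k\psi'_k$, so it is closable. Its closure is affiliated with $\mathcal M'$ and lowers $D$ by $k$. The partial isometry $V\in\mathcal M'$ in its polar decomposition also lowers $D$ by $k$, and $VV^*=E_k$. By (3.2),
$$\|E_k\Omega\|=\|V^*\Omega\|=x^k\|V\Omega\|\le x^k .$$
On the elements of $\mathcal M'$ of degree zero, the vacuum state is a trace, again by (3.2). Hence $E=\bigvee_{k>N}E_k$ satisfies $\|E\Omega\|^2\le\sum_{k>N}x^{2k}$.

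For large $N$ this is less than $\|E_0\Omega\|^2$, so that $v=E_0(1-E)\Omega\neq0$. The vector $v$ belongs to $\mathcal D$, has degree zero, and is killed by $\psi_k$ for $k>N$. By Lemma 4.1.2, the degrees in the module generated by $v$ are at least $-N(N+1)/2$. A nonzero vector of lowest degree in this module is killed by all positive modes, and lies in $E_0\mathcal F$. This is a contradiction.

Both signs occur, because the operator $(-1)^n$ on $\mathcal F_n$ changes $\psi_k$ into $-\psi_k$. ∎

We write $\mathcal K=\mathcal K_+$, with highest weight vector $|0\rangle$. Let $\mathcal K^0$ be the span of the vectors (4.3), and $L$ the degree operator on $\mathcal K$. We identify $\mathcal K_-$ with $\mathcal K$, with $\psi_k$ acting as $-\psi_k$. The even part of $\mathcal M$ is then the diagonal subalgebra
$$\mathcal M^{\rm ev}\simeq B(\mathcal K).$$
Apply (3.2) to $|v\rangle\langle0|$, for homogeneous $v\in\mathcal K^0$. We find
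$$\langle\Omega,M\Omega\rangle=\operatorname{tr}(x^{2L}M)/\operatorname{tr}x^{2L}\qquad(M\in B(\mathcal K)).\tag{4.4}$$
In particular $\mathcal F^{\rm ev}=\overline{\mathcal M^{\rm ev}\Omega}\simeq\mathcal K\otimes\overline{\mathcal K}$.

## 5. Vertex operator

### 5.1. The translation

Put
$$g(w)=\frac{(-x^2w^2;x^4)_\infty}{(-x^4w^2;x^4)_\infty},\qquad\tau(w)=\frac{x^{1/2}(w+w^{-1})}{g(w)g(w^{-1})}.$$
The function $\tau\in\mathcal O$ is real and odd. From $g(w)g(xw)=1+x^2w^2$ we get $\tau(w)\tau(xw)=1$. Hence $t(\xi)=\tau(x^{1/2}/\xi)$ has modulus one on $\mathbb T$. Expanding the logarithm gives
$$\xi\,t'(\xi)/t(\xi)=\varepsilon(\xi).\tag{5.1}$$
Thus $t$ is a diffeomorphism of $\mathbb T$.

Let $T$ be multiplication by $t(\xi_1)\cdots t(\xi_n)$ on $\mathcal F_n$. It is well defined because $t$ is odd. By (3.1), $\psi(f)$ is the sum of $z^*$ evaluated on $f(x^{1/2}/\xi)$ and $z$ evaluated on $\overline{f(x^{-1/2}/\xi)}$. Therefore
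$$T\psi(f)T^{-1}=\psi(\tau f).$$
So $M\mapsto TMT^{-1}$ is a normal unital endomorphism of $\mathcal M$. For $u\in\mathbb T$ we set $T(u)=u^DTu^{-D}$. It corresponds in the same way to $\tau(w/u)$.

### 5.2. Existence, and a base of $\mathcal K$

Let $f_0\in\mathcal O$ be real. We say that $\Phi\in B(\mathcal K)$ has *type $f_0$* if $\Phi e^{i\psi(f)}=e^{i\psi(f_0f)}\Phi$ for all real $f$. Types multiply under composition.

If $\Phi$ has type $\tau^N$, then as sesquilinear forms on $\mathcal K^0$ we have, for every $k\in\mathbb Z$,
$$\Phi\,\psi\bigl(w^kg(w)^N\bigr)=x^{N/2}\,\psi\bigl(w^k(w+w^{-1})^Ng(w^{-1})^{-N}\bigr)\,\Phi .\tag{5.2}$$
On the left stands $\psi_k$ plus higher modes, and on the right $\psi_{k+N}$ plus lower modes. So each matrix element of (5.2) involves only finite sums.

**Lemma 5.2.1.** *Let $N\ge1$. A form $\Phi$ satisfying (5.2) is determined by the $2^{N-1}$ numbers*
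$$\langle0|\Phi\,\psi_{-n_1}\cdots\psi_{-n_r}|0\rangle,\qquad N>n_1>\dots>n_r>0 .$$

*Proof.* For $k\le-N$, (5.2) expresses $\langle0|\Phi\psi_k|v\rangle$ through values of $\langle0|\Phi$ on vectors of smaller degree. This determines $\langle0|\Phi$. For $k+N>0$, it expresses $\langle\psi_{-k-N}v|\Phi$ through forms $\langle v'|\Phi$ with $v'$ of smaller degree. ∎

**Proposition 5.2.2.** *There is a unique isometry $\phi$ of type $\tau$ with $\langle0|\phi|0\rangle>0$. Put $\phi(u)=u^L\phi u^{-L}$. For $u\in\mathbb T$ and $M\in B(\mathcal K)$ we have*
$$\phi(su)^*\phi(s'u)=\delta_{ss'},\qquad\sum_s\phi(su)\phi(su)^*=1,\tag{5.3}$$
$$T(u)MT(u)^{-1}=\sum_s\phi(su)M\phi(su)^* .\tag{5.4}$$
*Moreover $\phi(u)^*=\phi(xu)$ as forms on $\mathcal K^0$.*

*Proof.* Compose the representation $\mathcal K$ with $M\mapsto TMT^{-1}$. By Theorem 4.2.1, the result is a direct sum of copies of $\mathcal K_+$ and $\mathcal K_-$. The multiplicity spaces are the spaces of operators of type $\tau$ and $-\tau$.

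Conjugation by $(-1)^L$ exchanges these two spaces. By Lemma 5.2.1 they have dimension at most one. So both multiplicities equal one, and $\langle0|\phi|0\rangle\ne0$. This gives (5.3) and (5.4) for $u=1$. The general case follows by rotation.

Take the adjoint of (5.2) for $N=1$ and use $g(w)g(xw)=1+x^2w^2$. We find that $x^{-L}\phi^*x^L$ also satisfies (5.2). It has the same vacuum expectation as $\phi$, so it equals $\phi$. ∎

**Theorem 5.2.3.** *The normally ordered vectors form a base of $\mathcal K^0$. Hence $\operatorname{tr}t^L=\prod_{n\ge1}(1+t^n)$.*

*Proof.* The $2^{N-1}$ operators $\phi(s_1)\cdots\phi(s_N)$ with $s_1\cdots s_N=1$ have type $\tau^N$. They are linearly independent by (5.3). On their span, the linear map to $\mathbb C^{2^{N-1}}$ given by Lemma 5.2.1 is injective, hence bijective. So the normally ordered vectors with $n_1<N$ are linearly independent. ∎

### 5.3. Commutation relation

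By (5.3), we have unitary operators
$$U(u_1,\dots,u_n):(\mathbb C^2)^{\otimes n}\otimes\mathcal K\to\mathcal K,\qquad|s_1,\dots,s_n\rangle\otimes v\mapsto\phi(s_1u_1)\cdots\phi(s_nu_n)v .$$
The operator $\phi(s_1u_1)^*\phi(s_2u_2)^*\phi(u_1)\phi(u_2)$ intertwines $\mathcal K_+$ with $\mathcal K_{s_1s_2}$. So it is a scalar, and vanishes if $s_1\ne s_2$. By rotation, the scalar depends only on $\zeta=u_2/u_1$. Hence
$$\phi(u_1)\phi(u_2)=\sum_s\tilde C_s(\zeta)\,\phi(su_2)\phi(su_1).\tag{5.5}$$

Put $\tilde R_0=\tilde C_++\tilde C_-$ and $\tilde R_1=\tilde C_+-\tilde C_-$, and define the matrix $\tilde R$ as in (2.2). Then (5.5) reads
$$U(u_1,u_2)=U(u_2,u_1)\,\tilde R(u_2/u_1).\tag{5.6}$$
So $\tilde R$ is unitary. Reordering $U(u_1,u_2,u_3)$ in two ways shows that it satisfies (Y).

## 6. Two point functions

### 6.1. Summary

Let $P_n$ be the projection onto the degree $n$ part of $\mathcal K$, and let $|1\rangle$ be $\psi_{-1}|0\rangle$ divided by its norm. For $e=0,1$ put
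$$F_e(\zeta)=\sum_{n\ge0}\zeta^n\langle0|\phi P_n\phi|e\rangle .$$
Taking matrix elements of (5.5), we obtain on $\mathbb T$
$$F_0(\zeta)=\tilde R_0(\zeta)F_0(\zeta^{-1}),\qquad\zeta^{-1}F_1(\zeta)=\tilde R_1(\zeta)F_1(\zeta^{-1}).\tag{6.1}$$

**Theorem 6.1.1.** *We have $F_e(\zeta)=F_e(0)G_e(\zeta)$ with $F_e(0)\ne0$. Consequently $\tilde R=R$.*

We first prove this for small $x$ and then continue analytically.

### 6.2. The first coefficients

By (4.1), (4.2) and (2.1),
$$\|\psi_{-1}|0\rangle\|^2=\kappa^2(x+x^{-1}-\beta_{0,1})=\frac{\kappa^2}\mu,\qquad\mu=\frac{x(1-y^2)}{1-p},$$
$$\psi_0|1\rangle=-\kappa\beta_{1,1}|1\rangle,\qquad\beta_{1,1}=\frac{y(1-x^2)}{x(1-y^2)} .$$
Write $\phi_{ab}=\langle a|\phi|b\rangle$. Relation (5.2) with $N=1$ and $k=-1,0$ gives
$$\phi_{01}=\sqrt{x\mu}\;\phi_{00},\qquad\phi_{10}=\sqrt{\mu/x}\;\phi_{00},\qquad\phi_{11}=-\mu\beta_{1,1}\,\phi_{00}.$$
Thus $F_0(0)=\phi_{00}^2$ and $F_1(0)=\sqrt{x\mu}\,\phi_{00}^2$. Comparing with (2.1), we see that
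$$F_e(\zeta)/F_e(0)=G_e(\zeta)+O(\zeta^2).\tag{6.2}$$

Put $w_n=\|P_n\phi|0\rangle\|^2$. Since $\phi^*=\phi(x)$, we have $P_n\phi^*|0\rangle=x^nP_n\phi|0\rangle$. So both series converge absolutely for $|\zeta|\le x^{-1}$, and
$$F_0(\zeta)=\sum_nw_n(x\zeta)^n,\qquad F_0(x^{-1})=1,\qquad F_1(x^{-1})=0 .\tag{6.3}$$
From (5.3) we get
$$\sum_{n\ \rm even}w_n=\sum_nx^{2n}w_n=\tfrac12 .$$
Therefore $w_0\ge\frac12-x^2$ and $w_2\le x^2$. The $n$-th coefficient of $F_e$ is at most $x^nw_n^{1/2}$ in modulus. Hence, as $x\to0$, uniformly for $|\zeta|\le2$ and $|y|<x$,
$$F_0(\zeta)/F_0(0)=1+x\zeta+O(x^2),\qquad F_1(\zeta)/F_1(0)=1-y\zeta+O(x^2).\tag{6.4}$$

### 6.3. Proof of Theorem 6.1.1

In Steps 1 and 2 we assume that $x$ is small and $|y|<x/2$.

**Step 1: $\tilde R$ is proportional to $R$.** By (6.1) and (6.4), $\tilde R$ is analytic and $\tilde R(1)=1$. Its derivative at $1$ has the form (2.3), with real couplings
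$$\bigl(2(x-y),\,2(x+y),\,1\bigr)+O(x^2).$$
By (1.1) and the inverse function theorem, this triple equals $\nu\cdot(J_1,J_2,J_3)(x',y')$ for some
$$x'=x+O(x^2),\qquad y'=y+O(x^2),\qquad\nu=1+O(x^2).$$
By Lemma A.1, $\tilde R(e^{i\theta})$ is proportional to $R(e^{i\nu\theta};x',y')$ for all real $\theta$.

The argument of $\tilde R_0/\tilde R_1$ increases by $2\pi$ along $\mathbb T$. The same is true of $R_0/R_1$, whose argument is strictly increasing. Hence $\nu=1$.

Now compare $F_0/F_1$ with
$$\frac{G_0}{G_1}(\zeta;x',y')=\frac{(x'y'^2\zeta;p')_\infty(x'^2y'\zeta;p')_\infty}{(x'\zeta;p')_\infty(y'\zeta;p')_\infty}=1+\frac{x'+y'}{1+x'y'}\,\zeta+\cdots,\qquad p'=x'^2y'^2 .$$
Their quotient is holomorphic on the closed unit disc and invariant under $\zeta\mapsto\zeta^{-1}$. So it is constant.

By (6.3), the displayed function has a pole at $x^{-1}$. Its only pole near this point is $1/x'$. Thus $x'=x$, and then $y'=y$ by (6.2). We have shown that
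$$\tilde R(\zeta)=\frac{E(\zeta)}{E(\zeta^{-1})}\,R(\zeta),\qquad E=F_0/G_0,$$
and that $F_1/G_1$ is proportional to $E$.

**Step 2: $E$ is constant.** From (5.3) and (5.5) we get
$$\phi(u_2)^*\phi(u_1)=\sum_s\tilde C_s(s\zeta)\,\phi(su_1)\phi(su_2)^* .$$
Take the vacuum expectation. By (C) we have $\sum_sC_s(s\zeta)=R_0(1/x\zeta)$, so for $\zeta\in\mathbb T$
$$F_0(1/x\zeta)=\frac{E(\zeta)}{E(\zeta^{-1})}\cdot\frac{G_0(1/x\zeta)}{G_0(x\zeta)}\,F_0(x\zeta).$$
Put $K(\zeta)=E(\zeta)E(x\zeta)$, which is holomorphic for $|\zeta|<x^{-1}$. The identity says
$$F_0(1/x\zeta)\,E(\zeta^{-1})=G_0(1/x\zeta)\,K(\zeta).$$
Both sides are holomorphic for $1<|\zeta|<x^{-1}$ and continuous up to $\mathbb T$. Hence $K(\zeta)=K(1/x\zeta)$ in this annulus. So $K$ extends to the Riemann sphere and is constant. Comparing Taylor coefficients, we see that $E$ is constant.

**Step 3: general parameters.** Each Taylor coefficient of $F_e/F_e(0)$ is a finite expression in the $\langle v|\phi|v'\rangle/\phi_{00}$, for normally ordered $v,v'$, and in the inverse of a Gram matrix of normally ordered vectors.

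By Lemmas 4.1.2 and 5.2.1, these matrix elements and the Gram matrix are real analytic in $(x,y)$. By Theorem 5.2.3, the Gram matrix is invertible throughout the connected domain $0<x<1$, $|y|<x$. Hence $F_e/F_e(0)=G_e$ on the whole domain, and (6.1) gives $\tilde R=R$. ∎

### 6.4. The trace

We now solve the difference equations of [JMN]. Put
$$W(\zeta)=\operatorname{tr}\bigl(x^{2L}\phi(u_1)\phi(u_2)\bigr),\qquad\zeta=u_2/u_1 .$$

**Proposition 6.4.1.** *The function $W$ is holomorphic for $x^3<|\zeta|<x^{-1}$, and $W(-x)/W(x)=P$.*

*Proof.* Take a homogeneous orthonormal base of $\mathcal K$, with degrees $d_a$. The relation $\phi^*=\phi(x)$ reads $\phi_{ab}=x^{d_b-d_a}\overline{\phi_{ba}}$. Hence
$$W(\zeta)=\sum_{a,b}|\phi_{ba}|^2x^{d_a+d_b}\zeta^{d_b-d_a}.$$
Since $\|\phi\|=1$ and $\operatorname{tr}x^{2L}<\infty$, this converges absolutely for $x\le|\zeta|\le x^{-1}$. Exchanging $a$ and $b$ shows that $W(x^2/\zeta)=W(\zeta)$. This gives the stated domain. By (5.5) and Theorem 6.1.1, we also have $W(\zeta)=R_0(\zeta)W(\zeta^{-1})$.

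Write $\log G_0=\sum\gamma_n\zeta^n/n$. The function
$$W_0(\zeta)=\exp\sum_{n\ge1}\frac{\gamma_n}n\,\frac{\zeta^n+x^{2n}\zeta^{-n}}{1-x^{2n}}$$
is holomorphic and nonzero in the same annulus, and satisfies the same two equations. Therefore $W/W_0$ extends to a holomorphic function on $\mathbb C^\times/x^{2\mathbb Z}$, and is constant.

For odd $n$ we have $x^n\gamma_n=(x^{2n}-p^n)/(1-p^n)$. So
$$\log\frac{W_0(-x)}{W_0(x)}=-4\sum_{n\ \rm odd}\frac1n\Bigl(\frac{x^{2n}}{1-x^{2n}}-\frac{p^n}{1-p^n}\Bigr)=\log P .\qquad∎$$

## 7. The XYZ chain

### 7.1. Local operators

For an observable $A$ at the sites $1,\dots,n$, put
$$\pi(A)=U(1,\dots,1)\,(A\otimes1)\,U(1,\dots,1)^*\in B(\mathcal K)=\mathcal M^{\rm ev}.$$
By (5.4), conjugation by $T$ shifts the sites by one. So $\pi$ extends uniquely to a representation of $\mathfrak A$ on $\mathcal F$ in which $T$ implements the translation. It preserves $\mathcal F^{\rm ev}$ and $\mathcal F^{\rm odd}$.

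Let $\omega_+$ be the vector state of $\Omega$. It is translation invariant. Let $\omega_-$ be its image under the spin reversal, that is, under conjugation by $X$ at all sites.

Since $\pi(Z_1)=\sum_s\phi(s)\phi(-s)^*$ and $1=\sum_s\phi(s)\phi(s)^*$, formula (4.4) and Proposition 6.4.1 give
$$\omega_\pm(Z_j)=\pm W(-x)/W(x)=\pm P .\tag{7.1}$$

### 7.2. The Hamiltonian

Let $H$ be multiplication by $\sum_a\varepsilon(\xi_a)$ on $\mathcal F_n$. Put $V_\theta=T(e^{i\theta})T^{-1}$. By (5.1), $V_\theta$ is multiplication by
$$\exp\Bigl(i\sum_a\int_0^\theta\varepsilon(e^{i\vartheta}\xi_a)\,d\vartheta\Bigr).$$
Since $\varepsilon$ is bounded above and below by positive constants, $V_\theta v$ is differentiable at $\theta=0$ exactly when $v\in\operatorname{Dom}H$. The derivative is then $iHv$.

**Proposition 7.2.1.** *The group $e^{itH}$ implements the dynamics of the chain in $\pi$.*

*Proof.* Let $A$ be supported at the sites $2,\dots,n-1$, and put $u=e^{i\theta}$. By (5.4),
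$$V_\theta\,\pi(A)V_\theta^{-1}=U(u,1,\dots,1)\,(A\otimes1)\,U(u,1,\dots,1)^*,$$
where $U$ has $n+1$ arguments. By (5.6) and Theorem 6.1.1,
$$U(u,1,\dots,1)=U(1,\dots,1,u)\,R_{n,n+1}(u^{-1})\cdots R_{12}(u^{-1}).$$
By (2.3), conjugation by this product of R-matrices turns $A$ into $A+i\theta\sum_j[h_j,A]+O(\theta^2)$. The first two terms act only at the sites $1,\dots,n$. On such observables, conjugation by $U(1,\dots,1,u)$ agrees with $\pi$. Hence, in operator norm,
$$V_\theta\,\pi(A)V_\theta^{-1}=\pi\Bigl(A+i\theta\sum_j[h_j,A]\Bigr)+O(\theta^2).$$
It follows that $\pi(A)$ preserves $\operatorname{Dom}H$, and that $[H,\pi(A)]=\pi\bigl(\sum_j[h_j,A]\bigr)$ there.

By translation this holds for all local $A$. The local observables form a core for the generator of the dynamics, so the assertion follows. ∎

Since $H\ge0$ and $H\Omega=0$, the states $\omega_\pm$ are ground states.

### 7.3. Irreducibility

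**Proposition 7.3.1.** *The observables at the sites $j\ge1$ generate $B(\mathcal K)$.*

*Proof.* Let $M\in B(\mathcal K)$ commute with them. By (5.4), for every $n$ we have $M=T^nM_nT^{-n}$ with $M_n\in B(\mathcal K)$. By (3.2),
$$\|x^DT^{-n}M\Omega\|=\|M_n^*\Omega\|\le\|M\| .$$
So for each $\delta>0$, the spectral measure of $D/n$ in the vector $T^{-n}M\Omega$ gives mass at most $\|M\|^2x^{2n\delta}$ to $(-\infty,-\delta]$.

On the other hand, for real $r$,
$$T^ne^{irD/n}T^{-n}=V_{r/n}^{-n}\,e^{irD/n}\longrightarrow e^{-irH}\quad\text{strongly}.$$
Hence these measures converge to the spectral measure of $-H$ in $M\Omega$. The latter is therefore carried by $[0,\infty)$.

As $H\ge0$, we get $M\Omega\in\ker H=\mathbb C\Omega$. Since $\Omega$ is separating, $M$ is a scalar. ∎

### 7.4. Proof of Theorem 1.1.1

By Proposition 7.3.1, $\Omega$ is cyclic for $\pi(\mathfrak A)$ in $\mathcal F^{\rm ev}$. So $\mathcal F^{\rm ev}$ is the GNS space of $\omega_+$, and $H$ is its Hamiltonian.

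By §2.3, the commutant of $\pi(\mathfrak A)$ on $\mathcal F^{\rm ev}$ commutes with $e^{itH}$. So it preserves $\mathbb C\Omega$, and is trivial. Thus $\omega_\pm$ are pure.

For $n>0$, the function $\sum_a\varepsilon(\xi_a)$ is analytic and non-constant, so $H$ is absolutely continuous on $\mathcal F_n$. The space $\mathcal F_2$ contains nonzero functions supported arbitrarily near $\pm(1,1)$. So the gap is $2\varepsilon(1)$.

Let $\Theta=1\oplus(-1)$ be the central unitary of $\mathcal M$. It exchanges $\mathcal F^{\rm ev}$ and $\mathcal F^{\rm odd}$, and commutes with the sites $j\ge1$. The decomposition in the proof of Proposition 5.2.2 shows that $T\Theta T^{-1}$ acts on $\mathcal K_+$ as $\pi(X_1)$. Since $\Theta\,T\Theta T^{-1}$ is even, we get
$$T\Theta T^{-1}=\Theta\,\pi(X_1).\tag{7.2}$$
Iterating, $\Theta=T^{-n}\Theta T^n\,\pi(X_{1-n}\cdots X_0)$, and the first factor commutes with the sites $j>-n$. So conjugation by $\Theta$ reverses the spins at the sites $j\le0$. Hence $\mathcal F^{\rm odd}$ is the kink sector. This proves (ii).

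Part (iii) follows from Proposition 7.3.1, (4.4) and Theorem 5.2.3. Part (iv) is (7.1), after undoing the conjugation at the odd sites.

By Proposition B.2, every periodic ground state is a convex combination of $\omega_\pm$. In particular, conjugation by $Y$ at all sites exchanges $\omega_+$ and $\omega_-$, since it changes the sign of $Z_j$. For the original form of the Hamiltonian, this says that they are translates of each other. This proves (i). ∎

## Appendix A. Solutions of the Yang–Baxter equation

The following lemma is a form of an argument of Sutherland [S].

**Lemma A.1.** *Let $R(\theta)$, $\theta\in\mathbb R$, be a smooth family of invertible elements in the span of $1$, $X\otimes X$, $Y\otimes Y$, $Z\otimes Z$. Assume that $R(0)=1$, and that $R$ satisfies (Y) with additive arguments. Then $R'(0)$ modulo scalars determines $R$ up to a scalar function.*

*Proof.* We may normalize $\det R=1$. Put $r=R'(0)$. Differentiating (Y) in the second argument at $0$ gives
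$$(R'R^{-1})_{23}-(R^{-1}R')_{12}=R_{12}^{-1}\,r_{23}\,R_{12}-R_{23}\,r_{12}\,R_{23}^{-1}.$$
The operator $R^{-1}R'$ is a traceless element of the given span. So its partial trace over the first factor vanishes. Taking this partial trace, we obtain an ordinary differential equation for $R$ which depends only on $r$. ∎

## Appendix B. Periodic ground states

The idea is that a state with a bounded number of kinks looks like $\omega_+$ or $\omega_-$ at most sites. For a local observable $A$, let $\bar A_\ell$ be the average of its translates by $1,\dots,\ell$.

**Lemma B.1.** *Let $A$ be a local observable which is invariant under the spin reversal, with $\omega_+(A)=0$. Then $\|\Pi_n\pi(\bar A_\ell)\Pi_{n'}\|\to0$ as $\ell\to\infty$, for all $n,n'$.*

*Proof.* Let $Q_r$ be the projection of $\mathcal H^{\otimes n}$ onto the span of the monomials all of whose exponents exceed $r$ in modulus. Call a bounded operator $B:\mathcal H^{\otimes n'}\to\mathcal H^{\otimes n}$ *negligible* if $\|Q_rBQ_r\|\to0$ as $r\to\infty$.

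The tensor product of a negligible operator with a bounded operator on $\mathcal H$ is negligible. Each $\sigma_a$ is a transposition times a norm limit of operators which change the exponents by bounded amounts. So multiplication by $\sigma_a$ or $\Pi_n$, on either side, preserves negligibility.

Since $t$ is a diffeomorphism, $\sum_{j\in\mathbb Z}|\langle t^j\epsilon_k,F\rangle|^2\le\|F\|^2/\varepsilon(1)$ for $F\in\mathcal H$. Hence, on $\mathcal H^{\otimes n}$,
$$\Bigl\|\frac1\ell\sum_{j=1}^\ell T^j(1-Q_r)T^{-j}\Bigr\|\le\frac{n(2r+1)}{\ell\,\varepsilon(1)} .$$
By the Cauchy–Schwarz inequality, the averages $\ell^{-1}\sum_jT^jBT^{-j}$ of a negligible operator tend to zero in norm. It therefore suffices to show that $A_{n,n'}=\Pi_n\pi(A)\Pi_{n'}$ is negligible.

We use induction on $n+n'$. We have $A_{0,0}=0$. Taking adjoints, we may assume that $n\ge1$. We may also assume that $A$ is supported at the sites $1,\dots,m$.

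The operator $\pi(A)$ commutes with $\mathcal M'$. By (7.2) and the invariance of $A$, it also commutes with $T^m\mathcal MT^{-m}$. By (3.1),
$$z(t^m\epsilon_k)=T^m\bigl(x^{k/2}\psi_k-x^kz^*(\epsilon_{-k})\bigr)T^{-m},\qquad\tilde z(\epsilon_k)=x^{-k/2}\psi'_k-x^{-k}\tilde z^*(\epsilon_{-k}).$$
So, between fixed particle numbers, the commutator of $\pi(A)$ with $z(t^m\epsilon_k)$ has norm $O(x^k)$ for $k>0$. Its commutator with $\tilde z(\epsilon_k)$ has norm $O(x^{|k|})$ for $k\le0$.

Let $q_+$ be the projection of $\mathcal H$ onto the span of the $t^m\epsilon_k$ with $k>0$. Let $q_-$ be the projection onto the span of the $\epsilon_k$ with $k\le0$. A superscript indicates the variable on which they act. Then
$$q_+^{(1)}A_{n,n'}=\sqrt{n'/n}\;(q_+\otimes A_{n-1,n'-1})\,\Pi_{n'}+\sum_{k>0}t^m\epsilon_k\otimes B_k,\qquad\|B_k\|=O(x^k).$$
Both terms are negligible, the first by induction. In the same way, $q_-^{(n)}A_{n,n'}$ is negligible.

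Put $\varsigma=\sigma_1\cdots\sigma_{n-1}$, so that $\varsigma A_{n,n'}=A_{n,n'}$. The description of the $\sigma_a$ above gives
$$\bigl\|Q_r\bigl(q_-^{(1)}\varsigma-\varsigma\,q_-^{(n)}\bigr)\bigr\|\to0 .$$
So $q_-^{(1)}A_{n,n'}$ is negligible. Finally $1-q_+-q_-$ is compact, because $t$ is continuous. Hence $A_{n,n'}$ is negligible. ∎

**Proposition B.2.** *Every periodic ground state of $\sum_jh_j$ is a convex combination of $\omega_+$ and $\omega_-$.*

*Proof.* First let $\omega$ be a translation invariant ground state. By §2.3, $\omega(h_j)=\omega_+(h_j)$.

Let $\omega_\ell$ be the product of $\omega$ on the sites $1,\dots,\ell$ with $\omega_+$ on the remaining sites. It has the form $\sum_i\omega_+(B_i^*\,\cdot\,B_i)$, where the $B_i$ are supported at $1,\dots,\ell$ and $\sum_iB_i^*B_i=1$. So it is a normal state on $\mathcal F^{\rm ev}$. By Proposition 7.2.1, its energy is
$$\omega_\ell(H)=\sum_j\bigl(\omega_\ell(h_j)-\omega_+(h_j)\bigr).$$
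Only the terms $j=0,\ell$ are nonzero, so this is at most $4\|h\|$. Hence the probability of more than $n$ particles is at most $4\|h\|/(n\,\varepsilon(1))$, uniformly in $\ell$.

For $A$ as in Lemma B.1, it follows that $\omega(A)=\lim_\ell\omega_\ell(\bar A_\ell)=0$. Thus $\omega$ and $\omega_+$ agree on the observables invariant under the spin reversal. The sum of $\omega$ and its reversal is therefore $\omega_++\omega_-$. In particular $\omega\le\omega_++\omega_-$.

For a periodic ground state, apply this to the average of its translates. We see that it is dominated by a multiple of $\omega_++\omega_-$.

The states $\omega_\pm$ are distinct by (7.1), pure, and translation invariant. Hence they are disjoint, and every state dominated by a multiple of their sum is a convex combination of them. ∎

**Corollary B.3.** *Consider the XYZ chain on a ring of even length, and the normalized trace on its lowest eigenspace. As the length tends to infinity, this state converges to $\frac12(\omega_++\omega_-)$.*

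*Proof.* Every limit point is a periodic ground state which is invariant under the spin reversal. ∎
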